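\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\s}{\sigma}
\newcommand{\vs}{\varsigma}
\newcommand{\la}{\lambda}
\newcommand{\e}{\epsilon}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\Ai}{\operatorname{Ai}}

\begin{document}

\title[The extremal process for arbitrary speed functions]{The extremal process of branching Brownian motion with an arbitrary speed function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60J80, 60G70, 35K57, 82B44}
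\keywords{branching Brownian motion, variable speed, extremal processes, F-KPP equation, cluster point processes}

\begin{abstract}
We prove that the extremal process of variable speed branching Brownian motion converges in law for every speed function with a finite slope at $0$ and a positive slope at $1$. Nothing else is assumed about its shape or regularity. The limit is a Cox cluster process that depends only on the slopes of the speed function and of its concave hull at the two endpoints. When the hull is not linear, the intensity contains a positive stable factor. We compute the centring up to $o(1)$ for speed functions that stay below the diagonal and may touch it in the interior, and for strictly decreasing variance. The last result answers a question of Maillard and Zeitouni.
\end{abstract}

\maketitle

\section{Introduction}

Consider a Galton--Watson tree in continuous time in which each particle splits at rate one into $k\ge1$ particles with probability $p_k$, where $\sum kp_k=2$ and $K=\sum k(k-1)p_k<\infty$. A \emph{speed function} is a non-decreasing, right-continuous function $A$ on $[0,1]$ with $A(0)=0<A(1)$. Fix a time horizon $t$ and put $V(s)=tA(s/t)$. In \emph{variable speed branching Brownian motion} (BBM), each line of descent moves like $B_{V(s)}$, where $B$ is a Brownian motion, and two lines have independent increments after they separate. We write $x_k(s)$, $k\le n(s)$, for the positions at time $s$, and $M_t=\max_kx_k(t)$. The model goes back to Derrida and Spohn \cite{DS}. It is the continuous-time version of the continuous random energy model \cite{BK}.

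The choice $A(x)=x$ is standard BBM. Its maximum was analysed by Bramson \cite{Br} and by Lalley and Sellke \cite{LS}, and its extremal process was constructed in \cite{ABBS,ABK}. Bovier and Hartung found the extremal process for two speeds \cite{BH14}. In \cite{BH15} they treated the weak correlation regime, where $A(x)<x$ on $(0,1)$ and $A'(0)<1=A(1)<A'(1)$, under a regularity condition near the endpoints. They also posed the problem of describing the extremal process for all $A$. Certain $t$-dependent speed functions that approach the identity are covered in \cite{BH20,ABGH}.

Less is known for other shapes. For strictly decreasing variance, Fang and Zeitouni \cite{FZ} discovered a correction of order $t^{1/3}$ to the maximum, see also \cite{NRR,Mal}. Maillard and Zeitouni \cite{MZ} determined the centring up to $O(1)$. They proved convergence in law of the maximum after a further bounded shift depending on $t$, and left open whether this shift converges. For branching random walks with finitely many speeds, the maximum is known up to $O(1)$ \cite{Oui}, and \cite{Xie} proves tightness in a model whose variance decays to zero. To our knowledge, the extremal process has not been identified for any $A$ whose concave hull has a strictly concave piece. We identify it here for all $A$ at once.

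\subsection{Results}

Denote standard BBM by $\bar x_k(r)$ and its maximum by $\bar M_r$, and let $\bar m(r)=\sqrt2r-\frac3{2\sqrt2}\log r$. Let
\begin{align*}
W_\beta&=\lim_{r\uparrow\infty}\sum_ke^{\beta\bar x_k(r)-(1+\beta^2/2)r},\qquad 0\le\beta<\sqrt2,\\
W_{\sqrt2}=Z&=\lim_{r\uparrow\infty}\sum_k\big(\sqrt2r-\bar x_k(r)\big)e^{\sqrt2\bar x_k(r)-2r}
\end{align*}
be the limits of the McKean martingale and of the derivative martingale. They are a.s.\ positive, and $\E W_\beta=1$ for $\beta<\sqrt2$. By \cite{Br,LS} there is $C_*>0$ such that
\begin{equation}\label{LS}
\lim_{r\uparrow\infty}\P\big(\bar M_r-\bar m(r)\le y\big)=\E\, e^{-C_*Ze^{-\sqrt2y}}.
\end{equation}
For $\sqrt2\le\rho<\infty$, let $D^\rho$ be the limit in law of $\sum_k\delta_{\bar x_k(r)-\bar M_r}$ conditioned on $\bar M_r>\rho r$, see \cite{ABK,BH14}. We set $D^\infty=\delta_0$ and $\infty\cdot0=0$.

The limit process depends on four numbers, the slopes of $A$ and of its concave hull at the beginning and at the end:
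\[
\s_b^2=A'(0),\quad \s_e^2=A'(1),\quad \bar\s_b^2=\sup_{0<x\le1}\frac{A(x)}x,\quad \bar\s_e^2=\inf_{0<x\le1}\frac{A(1)-A(1-x)}x.
\]
We put
\[
\la_b=\frac{\sqrt2}{\bar\s_b},\qquad \la_e=\frac{\sqrt2}{\bar\s_e},\qquad \alpha=\frac{\la_b}{\la_e}\le1,\qquad W=W_{\la_b\s_b},\qquad \rho=\la_e\s_e\ge\sqrt2,
\]
and define the centring $m(t)$ as the quantile given by $\P(M_t\le m(t))=\E e^{-W}$.

\begin{theorem}\label{main}
Let $A$ be a speed function for which $A'(0)$ exists and is finite.
\begin{itemize}
\item[(i)] For all $y\in\R$,
\[
\lim_{t\uparrow\infty}\P\big(M_t-m(t)\le y\big)=\E\, e^{-We^{-\la_by}}.
\]
\item[(ii)] If also $A'(1)$ exists in $(0,\infty]$, then, in law and jointly with the maximum,
\[
\EE_t\equiv\sum_{k\le n(t)}\delta_{x_k(t)-m(t)}\longrightarrow\EE\equiv\sum_{i,j}\delta_{\pi_i+\s_e\Delta^{(i)}_j}.
\]
Here $(\pi_i)$ is a Cox process directed by $W^{1/\alpha}S\,\la_ee^{-\la_ex}dx$. The variable $S$ is independent of $W$ and positive $\alpha$-stable, $\E e^{-\theta S}=e^{-\theta^\alpha}$. The processes $\sum_j\delta_{\Delta_j^{(i)}}$ are copies of $D^\rho$, independent of each other and of $(\pi_i)$.
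\end{itemize}
\end{theorem}

\begin{remark}
If the hull is linear, then $\alpha=1$ and $S=1$. This gives the limits of \cite{BH15} and of the case $\s_1<\s_2$ in \cite{BH14}. If $\alpha<1$, the factor $S$ is what a Poisson cascade \cite{Ru} leaves behind when its genealogy is forgotten. It does not matter whether the hull bends at corners, along arcs, or on a Cantor set. The hypothesis $A'(0)<\infty$ is necessary: if $A'(0)=\infty$, then $M_t$ is not tight under any centring, see Section \ref{sec.max}.
\end{remark}

The speed function may also depend on $t$. For a non-decreasing, right-continuous $V=V_t$ on $[0,t]$ with $V(0)=0$, put $V^e(r)=V(t)-V(t-r)$. Consider the following conditions, as $t\uparrow\infty$ along any sequence.
\begin{itemize}
\item[(B)] $V(r)\to\s_b^2r$ for all $r>0$, and $\sup_{1\le r\le t}V(r)/r\to\bar\s_b^2\in(0,\infty)$.
\item[(E)] $V^e(r)\to\s_e^2r$ for all $r>0$, and $\inf_{1\le r\le t}V^e(r)/r\to\bar\s_e^2\in(0,\infty)$. The value $\s_e=\infty$ is allowed.
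\end{itemize}

\begin{theorem}\label{family}
Assertion (i) of Theorem \ref{main} holds under (B). Assertion (ii) holds under (B) and (E).
\end{theorem}

This clearly contains Theorem \ref{main}. It also explains why all the perturbations of the identity in \cite{BH20,ABGH} lead to the extremal process of standard BBM.

We next compute $m(t)$ in two cases. For $\sqrt2<\rho<\infty$, the limit
\[
\gamma_\rho=\lim_{r\uparrow\infty}\frac{\P(\bar M_r>\rho r)}{e^r\,\P(B_r>\rho r)}\in(0,1]
\]
exists by \cite{CR,BH14}. We set $\gamma_\infty=1$.

\begin{theorem}\label{below}
Let $A(x)\le x$ on $[0,1]$, $A(1)=1$ and $A'(0)<1<A'(1)\le\infty$. Let $p_A>0$ be the probability that a standard Brownian bridge is non-positive on the set $\mathcal C=\{x\in(0,1):A(x)=x\}$. Then
\[
m(t)=\sqrt2t-\frac1{2\sqrt2}\log t+\frac1{\sqrt2}\log\frac{\gamma_\rho\,p_A}{\sqrt{4\pi}}+o(1).
\]
\end{theorem}

When $\mathcal C$ is empty, $p_A=1$ and we recover the centring of \cite{BH14,BH15}.

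For the second case, let $-\omega_1>-\omega_2>\dots$ be the zeros of the Airy function $\Ai$. The critical travelling wave $w_*(y)=1-\E\exp(-Ze^{-\sqrt2y})$ satisfies
\begin{equation}\label{y0}
w_*(y)=(y+y_0+o(1))e^{-\sqrt2y},\qquad y\uparrow\infty,
\end{equation}
for a constant $y_0$ that depends only on the offspring law.

\begin{theorem}\label{concave}
Let $A(x)=\int_0^x\s(q)^2dq$, where $\s\in C^2([0,1])$ and $\s>0>\s'$ on $[0,1]$. Put $\nu=|\s'|/\s$. Then
\[
m(t)=\sqrt2\,t\int_0^1\s\,dx-\frac{\omega_1}{\sqrt2}\,t^{1/3}\int_0^1\s^{1/3}|\s'|^{2/3}dx-\frac{\s(1)}{\sqrt2}\log t+\frac{c_\s}{\sqrt2}+o(1),
\]
where
\[
c_\s=\s(1)\log\big(2\sqrt\pi\,C_*\nu(1)\big)-\frac12\int_0^1\s\,\frac{\nu'}\nu\,dx+\Big(\sqrt2y_0-\frac12\Big)\big(\s(0)-\s(1)\big).
\]
\end{theorem}

\begin{remark}
The first three terms are the centring of \cite{MZ}, rewritten for our branching rate. So the maximum converges in law with that centring, which settles the question raised there. Theorem \ref{main} adds the extremal process, with $W=Z$, $\alpha=\s(1)/\s(0)$ and $\rho=\sqrt2$. For general $A$ we do not obtain an expansion of $m(t)$; the centring is then specified only as a quantile.
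\end{remark}

\subsection{Outline of the proof}

The proof of Theorem \ref{family} uses no barrier and no information about the size of $M_t$. Monotonicity takes their place. Section \ref{sec.fk} derives two comparison principles from the Feynman--Kac representation, and Section \ref{sec.bbm} collects what we need about the last $r$ units of time. In Section \ref{sec.max} we bound the steepness of the tail of $M_t$ from below by comparison with a high-temperature partition function, and from above by a gradient estimate. The two bounds coincide and force the travelling wave. In Section \ref{sec.loc} a similar two-sided comparison locates the extremal particles at time $t-r$. It follows in Section \ref{sec.ep} that changing the test function in the Laplace functional only translates the wave. The wave decays at rate $\la_b$, while the translation is determined by $\la_e$, and this mismatch produces the stable variable. Sections \ref{sec.below} and \ref{sec.concave} prove Theorems \ref{below} and \ref{concave}.

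Several tools are classical. Steepness comparison goes back to \cite{KPP,McK}, the monotone use of the Feynman--Kac formula to \cite{Br}, and the path switching in Lemma \ref{tp} to \cite{KM}. Lemma \ref{grad} is a version of Hamilton's gradient estimate \cite{Ham}. The treatment of Laplace functionals follows \cite{ABK,BH14}. The Airy scaling in Section \ref{sec.concave} is that of \cite{MZ,NRR}, and integral identities were used to locate F-KPP fronts in \cite{BBD}.

\section{The Feynman--Kac representation}\label{sec.fk}

Throughout, $C$ and $c$ denote positive constants that may change from line to line. For measurable $h:\R\to[0,1]$ and $0\le\tau\le t$, put
\[
u_h(\tau,x)=1-\E\prod_k\big(1-h(x-\hat x_k)\big),
\]
where the $\hat x_k$ are the displacements during $(t-\tau,t]$ of the descendants of one particle alive at time $t-\tau$. For $r\le\tau$, the function $u_h(\tau,\cdot)$ arises from $u_h(r,\cdot)$ by the same rule. Hence the statements of this section apply to any subinterval of $[0,t]$.

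Let $H=\1_{(-\infty,0)}$ and $u=u_H$. Then $u(t,x)=\P(M_t>x)$, the function $u(\tau,\cdot)$ is non-increasing, and for $x\ge0$,
\begin{equation}\label{first}
\P(B_{V^e(\tau)}>x)\le u(\tau,x)\le e^\tau\,\P(B_{V^e(\tau)}>x)\le e^{\tau-x^2/(2V^e(\tau))}.
\end{equation}
Let $f(u)=1-u-\sum_kp_k(1-u)^k$ and $g(u)=f(u)/u$. The function $f$ is concave, $g$ decreases from $g(0)=1$ to $g(1)=0$, and $1-g(u)\le Ku/2$.

Under $P_x$, let $Y_s=x-B_{V(s)}$. Conditioning on the first branching time shows that $u_h(t-s,Y_s)+\int_0^sf(u_h(t-q,Y_q))\,dq$ is a bounded martingale. Therefore
\begin{equation}\label{fk}
u_h(t,x)=E_x\Big[e^{\int_0^sg(u_h(t-q,Y_q))dq}\,u_h(t-s,Y_s)\Big],\qquad 0\le s\le t.
\end{equation}
The difference $u_h-u_{h'}$ satisfies the same formula with the potential $(f(u_h)-f(u_{h'}))/(u_h-u_{h'})$. This potential is bounded, and by concavity it is at most $g(u_{h'})$. Define a probability measure $Q_x$ by
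\[
\frac{dQ_x}{dP_x}=\frac1{u(t,x)}\,e^{\int_0^tg(u(t-q,Y_q))dq}\,\1_{\{Y_t<0\}}.
\]
Taking $h'=H$, we obtain, whenever $V^e(r)>0$,
\begin{equation}\label{stab}
\Big|\frac{u_h(t,x)}{u(t,x)}-1\Big|\le E^{Q_x}\Big|\frac{u_h(r,Y_{t-r})}{u(r,Y_{t-r})}-1\Big|.
\end{equation}

We say that $h$ is \emph{steeper} than $h'$, and write $h\succ h'$, if there are no $z\in\R$ and $x<x'$ with $h(x)<h'(x+z)$ and $h(x')>h'(x'+z)$. This relation is invariant under translation of either function and is closed under pointwise limits. We have $H\succ h$ for all $h$. If $w$ is continuous and strictly decreasing from $1$ to $0$, then $h\succ w$ means that $w^{-1}(h(x))-x$ is non-decreasing, and $w\succ h$ means that it is non-increasing.

\begin{lemma}\label{tp}
(a) If $h\succ h'$, then $u_h(t,\cdot)\succ u_{h'}(t,\cdot)$.

(b) The law of $Y_{t-r}$ under $Q_x$ is stochastically non-decreasing in $x$.
\end{lemma}

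\begin{proof}
For a bounded potential $k$, let $\Pi\phi(x)=E_x[e^{\int_0^sk(q,Y_q)dq}\phi(Y_s)]$. Let $\phi_1,\phi_2\ge0$ be bounded, with $\phi_1(y')\phi_2(y)=0$ whenever $y<y'$. We claim that
\begin{equation}\label{km}
\Pi\phi_1(x)\,\Pi\phi_2(x')\ge\Pi\phi_1(x')\,\Pi\phi_2(x)\qquad\text{for }x<x'.
\end{equation}
Write the difference of the two sides as an expectation over independent Brownian paths $x-B$ and $x'-B'$. If they meet before time $V(s)$, exchange them at their first meeting. This preserves their joint law and the product of the exponential weights, and it reverses the sign of $\phi_1(Y_s)\phi_2(Y'_s)-\phi_1(Y'_s)\phi_2(Y_s)$. So this event contributes zero. On its complement $Y_s<Y'_s$, and the integrand is non-negative.

For (a), apply \eqref{km} with $s=t$ to the positive and negative parts of $h-h'(\cdot+z)$, using the potential of the corresponding difference of solutions. For (b), take $s=t-r$, $k(q,\cdot)=g(u(t-q,\cdot))$, $\phi_1=u(r,\cdot)\1_{(-\infty,z]}$ and $\phi_2=u(r,\cdot)\1_{(z,\infty)}$.
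\end{proof}

\begin{lemma}\label{grad}
Let $0\le r<\tau\le t$ and $v=V^e(\tau)-V^e(r)>0$. For $x\in\R$ and $y\ge0$,
\[
u(\tau,x+y)\ge u(\tau,x)\exp\Bigg(-y\sqrt{\frac{2(\tau-r-\log u(\tau,x))}v}-\frac{y^2}{2v}\Bigg).
\]
\end{lemma}

\begin{proof}
We may take $\tau=t$. Put $s=t-r$, so that $v=V(s)$. By \eqref{fk}, $u(t,x)=E_x\Phi(Y)$, where $0\le\Phi\le e^s$. The functional $\Phi$ does not decrease if the path is raised while $Y_s$ is kept fixed. By the Cameron--Martin formula,
\[
u(t,x+y)=E_x\Big[\Phi\big(Y+y(1-V(\cdot)/v)\big)e^{-yB_v/v-y^2/(2v)}\Big]\ge u(t,x)\,E^{Q_x}\big[e^{-yB_v/v}\big]e^{-y^2/(2v)}.
\]
For $\theta>0$, Jensen's inequality gives
\[
\theta E^{Q_x}B_v\le\log E^{Q_x}e^{\theta B_v}\le\theta^2v/2+s-\log u(t,x).
\]
Thus $E^{Q_x}B_v\le\sqrt{2v(s-\log u(t,x))}$. A second use of Jensen's inequality concludes the proof.
\end{proof}

\section{Asymptotic behaviour of BBM}\label{sec.bbm}

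Let $\HH$ be the set of continuous $h:\R\to[0,1]$ that equal $1$ on $(-\infty,-R]$ and $0$ on $[R,\infty)$ for some $R$. Write $\bar u_h$ and $\bar u$ for the functions $u_h$ and $u$ of standard BBM. With $\Delta_j$ the atoms of $D^\rho$, put
\[
\kappa(h)=\int_\R\la_ee^{-\la_ep}\,\E\Big[1-\prod_j\big(1-h(-p-\s_e\Delta_j)\big)\Big]dp\in(0,\infty).
\]
Then $\kappa(H)=1$ and $\kappa(h(\cdot+z))=e^{-\la_ez}\kappa(h)$. We use three known facts about standard BBM. In the first two, $h\in\HH\cup\{H\}$.

\smallskip
\noindent(F1) \cite{Br}, \cite[Theorem 2.1 and Section 4]{ABK}. The limit
\[
C(h)=\lim_{q\uparrow\infty}\sqrt{2/\pi}\int_0^\infty\bar u_h(q,y+\sqrt2q)\,ye^{\sqrt2y}dy
\]
exists, and $\bar u_h(r,\bar m(r)+z)\to1-\E\exp(-C(h)Ze^{-\sqrt2z})$ uniformly in $z$. Moreover $C(h)=C_*\kappa(h)$, where $\kappa$ is taken with $\s_e=1$ and $\la_e=\rho=\sqrt2$.

\smallskip
\noindent(F2) \cite[Proposition 8.3]{Br}, \cite[Proposition 4.3]{ABK}. Let $q$ be large, $r,z\ge8q$ and $x=\bar m(r)+z-\sqrt2r$. Up to a factor that tends to $1$ as $q\uparrow\infty$, uniformly in $r$ and $z$, the value $\bar u_h(r,\bar m(r)+z)$ equals
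\[
\frac{e^{-\sqrt2x}}{\sqrt{2\pi(r-q)}}\int_0^\infty\bar u_h(q,y+\sqrt2q)\,e^{\sqrt2y-\frac{(y-x)^2}{2(r-q)}}\Big(1-e^{-\frac{2yz}{r-q}}\Big)dy.
\]

\noindent(F3) \cite[Sections 3 and 7]{BH14}. If $y_r/r\to\rho\in(\sqrt2,\infty)$, then $\bar u(r,y_r)\sim\gamma_\rho e^r\P(B_r>y_r)$. Conditionally on $\bar M_r>y_r$, the pair $(\bar M_r-y_r,\sum_k\delta_{\bar x_k(r)-\bar M_r})$ converges in law to an exponential variable of parameter $\rho$ and an independent copy of $D^\rho$.

\smallskip
For a function $F$ of $(t,r,y)$ we write $F\rightsquigarrow\ell$ if
\[
\lim_{\delta\downarrow0}\limsup_{r\uparrow\infty}\limsup_{t\uparrow\infty}\sup_{y:\,|y/V^e(r)-\la_e|\le\delta}|F-\ell|=0.
\]

\begin{lemma}\label{ratio}
Assume (E). If $h\in\HH$ and $\kappa(h)=1$, then $u_h(r,y)/u(r,y)\rightsquigarrow1$. If $\rho>\sqrt2$, then $u(r,y)/(e^r\P(B_{V^e(r)}>y))\rightsquigarrow\gamma_\rho$.
\end{lemma}

\begin{proof}
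Suppose first that $\s_e<\infty$. By scaling we may take $\s_e=1$, so that $\la_e=\rho$. For fixed $r$, the functions $u_h(r,\cdot)$ and $u(r,\cdot)$ converge locally uniformly to $\bar u_h(r,\cdot)$ and $\bar u(r,\cdot)$ as $t\uparrow\infty$. The second claim now follows from (F3). For the first, we must show that $\bar u_h(r,y_r)/\bar u(r,y_r)\to1$ whenever $y_r/r\to\rho$.

If $\rho>\sqrt2$, condition on $\bar M_r>y_r-R$. By (F3) this event has probability asymptotic to $e^{\rho R}\bar u(r,y_r)$, and the ratio tends to $\kappa(h)=1$.

If $\rho=\sqrt2$, we may assume that $z=y_r-\bar m(r)$ converges in $[-\infty,\infty]$. If the limit is not $+\infty$, the claim follows from (F1), because $C(h)=C(H)$. If it is $+\infty$, we use (F2), where now $x$ and $z$ are $o(r)$. For fixed $q$, the function $\bar u_h(q,\cdot)$ has a Gaussian tail. By dominated convergence, the expression in (F2) is asymptotic to $\int_0^\infty\bar u_h(q,y+\sqrt2q)ye^{\sqrt2y}dy$ times a factor that does not depend on $h$. Letting $q\uparrow\infty$, we find the limit $C(h)/C(H)=1$.

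Suppose now that $\s_e=\infty$. Fix $r$, put $v=V^e(r)\to\infty$, and let $y/v\to\la>0$. For $h\in\HH\cup\{H\}$, the difference $e^r\E h(y-B_v)-u_h(r,y)$ is non-negative and at most the expected number of pairs of particles above $y-R$. Consider a pair that separates at time $t-q$. The average of its two displacements has variance $v-V^e(q)/2$. So the expected number of pairs is at most
\[
K\int_0^re^{r+q}\,\P\big(B_{v-V^e(q)/2}>y-R\big)dq=o\big(\P(B_v>y)\big),
\]
by dominated convergence, since $V^e(q)\to\infty$ for each $q>0$. Finally, $\E h(y-B_v)/\P(B_v>y)\to\int\la e^{-\la p}h(-p)\,dp$, and this is continuous in $\la$. Both claims follow.
\end{proof}

\section{The McKean martingale and the law of the maximum}\label{sec.max}

In this section we assume (B). For $0<\la\le\la_b$, put
\[
w_\la(x)=1-\E\exp\big(-W_{\la\s_b}e^{-\la x}\big),\qquad w=w_{\la_b}.
\]
As $\la\uparrow\la_b$, suitable translates of $w_\la$ converge pointwise to $w$. This is obvious if $\s_b=0$. If $\s_b>0$ and $\beta=\la\s_b$, then $w_\la(\s_b\,\cdot)$ solves $\frac12\phi''+(\frac\beta2+\frac1\beta)\phi'+f(\phi)=0$, and it is the only solution decreasing from $1$ to $0$, up to translation \cite{KPP,McK,Kyp}. After normalising by $\phi(0)=1/2$, any limit of such solutions is again such a solution, and the claim follows.

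The next lemma is the usual $L^p$ argument \cite{Big}. See \cite{Wu} for related results on time-inhomogeneous branching random walks.

\begin{lemma}\label{mckean}
Let $0<\la<\la_b$ and $\mathcal W(s)=\sum_ke^{\la x_k(s)-s-\la^2V(s)/2}$. Then $\mathcal W(t)$ converges in law to $W_{\la\s_b}$.
\end{lemma}

\begin{proof}
Choose $p\in(1,2]$ with $p\la^2\bar\s_b^2<2$. Let $n\in\mathbb N$ and $n\le s\le(n+1)\wedge t$. Given the process up to time $n$, the increment $\mathcal W(s)-\mathcal W(n)$ is a weighted sum of i.i.d.\ centred variables. Their $p$-th absolute moment is at most $Ce^{p(p-1)\la^2(V(s)-V(n))/2}$, by H\"older's inequality and $\E\,n(1)^2<\infty$. The von Bahr--Esseen inequality gives
\[
\E|\mathcal W(s)-\mathcal W(n)|^p\le Ce^{-(p-1)(n-p\la^2V(s)/2)}\le Ce^{-cn}
\]
for all large $t$. Hence $\|\mathcal W(t)-\mathcal W(n)\|_p\le Ce^{-cn}$. For fixed $n$, the variable $\mathcal W(n)$ converges in law to the McKean martingale of parameter $\la\s_b$ at time $n$.
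\end{proof}

\begin{proof}[Proof of Theorem \ref{family}, assertion (i)]
By Helly's theorem, every sequence of times has a subsequence along which
\[
U_r(x)=\lim u(t-r,m(t)+x)
\]
exists for all $x\in\R$ and all integers $r\ge0$. By the definition of $m(t)$, we have $U_0(0)=w(0)$. It suffices to show that $U_0\succ w$ and $w\succ U_0$. Indeed, $w^{-1}(U_0(x))-x$ is then constant, so $U_0=w$.

\emph{Step 1: $U_0\succ w$.} Let $\la<\la_b$ and $h(x)=1-\exp(-e^{-\la x})$. By Lemma \ref{mckean},
\[
u_h\big(t,x+t/\la+\la V(t)/2\big)=1-\E\exp\big(-e^{-\la x}\mathcal W(t)\big)\to w_\la(x).
\]
Since $H\succ h$, Lemma \ref{tp}(a) gives $U_0\succ w_\la$. Now let $\la\uparrow\la_b$.

\emph{Step 2: $w\succ U_0$.} There are times $s_t\le t$ with $s_t\to\infty$ and $V(s_t)/s_t\to\bar\s_b^2$. If $\s_b=\bar\s_b$, any sufficiently slowly growing $s_t$ will do. Otherwise take near-maximisers in (B); they tend to infinity because $V(r)/r\to\s_b^2$ uniformly on compact subsets of $[1,\infty)$. Lemma \ref{grad}, with $(t-r,t-s_t)$ in place of $(\tau,r)$, yields
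\begin{equation}\label{slope}
U_r(x+y)\ge e^{-\la_by}U_r(x),\qquad x\in\R,\ y\ge0.
\end{equation}
So $U_r$ is continuous, and the convergence to it is locally uniform. The branching property at time $r$ then gives $U_0=T_rU_r$, where
\[
T_rh(x)=1-\E\prod_k\big(1-h(x-\s_b\bar x_k(r))\big).
\]
By \eqref{slope}, the function $h_0(x)=1\wedge e^{-\la_bx}$ is steeper than $U_r$. Hence $T_rh_0\succ U_0$ for every $r$.

Let $\beta=\la_b\s_b$. Put $a_r=e^{-(1+\beta^2/2)r}$ if $\beta<\sqrt2$, and $a_r=\sqrt{\pi r/2}\,e^{-2r}$ if $\beta=\sqrt2$. Then $a_r\sum_ke^{\beta\bar x_k(r)}\to W$ in probability. For $\beta=\sqrt2$ this is the Seneta--Heyde theorem of \cite{AS}. By \eqref{LS}, the largest term of the sum tends to zero in probability. Therefore $T_rh_0(x-\la_b^{-1}\log a_r)\to w(x)$, and so $w\succ U_0$.
\end{proof}

\begin{remark}
If $A'(0)=\infty$, then $V(1)\to\infty$. Lemma \ref{grad} with $\tau=t$ and $r=t-1$ then shows that $u(t,x_t+y)-u(t,x_t)\to0$ for any sequence $x_t$ and any fixed $y$. So no centring makes $M_t$ tight.
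\end{remark}

\section{Position of extremal particles at time $t-r$}\label{sec.loc}

We now assume (B) and (E). Under $Q_x$, the variable $Y_{t-r}$ is the distance that remains to be covered in the last $r$ units of time.

\begin{proposition}\label{loc}
Fix $y\in\R$ and let $x=m(t)+y$. For all $\delta,\theta>0$,
\begin{gather*}
\lim_{r\uparrow\infty}\limsup_{t\uparrow\infty}Q_x\big(|Y_{t-r}/V^e(r)-\la_e|>\delta\big)=0,\\
\sup_{r\ge1}\limsup_{t\uparrow\infty}E^{Q_x}\exp\big(\theta(Y_{t-r})_+/V^e(r)\big)<\infty.
\end{gather*}
\end{proposition}

\begin{proof}
We compare with $P_z^-=P_z(\,\cdot\mid Y_t<0)$. Write $z=\la V(t)$ with $\la>0$. Under $P_z^-$,
\begin{equation}\label{bridge}
Y_{t-r}=\la V^e(r)+\Big(1-\frac{V^e(r)}{V(t)}\Big)Y_t+G_r.
\end{equation}
Here $G$ is a time-changed Brownian bridge, independent of $Y_t$, with $\E G_r^2\le V^e(r)\wedge V(t-r)$. Moreover $P_z^-(Y_t<-q)\le e^{-\la q}$ for $q\ge0$. Hence, for each $\delta>0$ and locally uniformly in $\la$,
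\begin{equation}\label{conc}
P_z^-\big(|Y_{t-r}-\la V^e(r)|>\delta V^e(r)\big)\le Ce^{-cV^e(r)}.
\end{equation}
The density of $Q_z$ with respect to $P_z^-$ is $\Phi/E_z^-\Phi$, where
\[
\Phi=\exp\Big(-\int_0^t\big(1-g(u(r,Y_{t-r}))\big)dr\Big)\le1
\]
is a non-decreasing functional of the path.

\emph{Upper bound.} Take $\la>\la_e$ and $z=\la V(t)$. By \eqref{first} and (E), $m(t)\le(\la_e+o(1))V(t)$. So $x\le z$ for large $t$. Choose $\delta<\la-\la_e$. By \eqref{first} and (E), we have $u(r,y')\le e^{-cr}$ for all $r\in[1,t]$ and $y'\ge(\la-\delta)V^e(r)$. Together with \eqref{conc} and $1-g(u)\le Ku/2$, this shows that $E_z^-|\log\Phi|\le C$. By Jensen's inequality, $Q_z\le CP_z^-$.

By Lemma \ref{tp}(b), $E^{Q_x}\phi(Y_{t-r})\le CE_z^-\phi(Y_{t-r})$ for every non-decreasing $\phi\ge0$. By \eqref{bridge} and \eqref{conc}, this proves the exponential moment bound. Since $\la>\la_e$ is arbitrary, it also proves the upper half of the first assertion.

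\emph{Lower bound.} As in Section \ref{sec.max}, there are $\tau=\tau_t\le t$ with $\tau\to\infty$ and $V^e(\tau)/\tau\to\bar\s_e^2$. Fix $0<\la<\la'<\la_e$, and now put $z=\la V^e(\tau)$ and $z'=\la'V^e(\tau)$.

We first show that $u(\tau,z')\to1$. Let $\hat\s^2=\inf_{1\le r\le t}V^e(r)/r$. In the tree growing from one particle at time $t-\tau$, keep one descendant at time $t$ of each particle alive at time $t-1$. Two kept particles that separate at time $t-r$ have covariance
\[
V^e(\tau)-V^e(r)\le V^e(\tau)-\hat\s^2(r-1).
\]
The right-hand side is the covariance of $\hat\s\bar x_k(\tau-1)+\mathcal N$, where $\mathcal N$ is one independent Gaussian variable of variance $V^e(\tau)-\hat\s^2(\tau-1)=o(\tau)$. The two families have equal variances. By Slepian's lemma, applied given the tree, the maximal displacement is with high probability at least $(\sqrt2\bar\s_e-o(1))\tau=(\la_e-o(1))V^e(\tau)$. Thus $u(\tau,z')\to1$.

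Next, let $\tilde u$ evolve from the data $u(\tau,\cdot)\1_{(-\infty,z]}$ at time $\tau$. Then $\tilde u\le u$, so $g(\tilde u)\ge g(u)$, and \eqref{fk} gives
\[
u(t,x)\,Q_x(Y_{t-\tau}\le z)\le\tilde u(t,x)\le\P\Big(\max_kx_k(t-\tau)\ge x-z\Big)\le\frac{u(t,x+z'-z)}{u(\tau,z')}.
\]
The last step follows by considering the descendants of the leading particle at time $t-\tau$. Since $z'-z\to\infty$, assertion (i) shows that $Q_x(Y_{t-\tau}\le z)\to0$.

By the Markov property and Lemma \ref{tp}(b), it remains to bound $Y_{t-r}$ from below under the measure $Q_z$ that belongs to the interval $[t-\tau,t]$. We use \eqref{bridge} for this interval. A Brownian bridge has non-negative covariances. So under $P_z^-$ the path is a sum of non-negative multiples of the independent variables $Y_t$ and $G_r$, and of a process independent of both. Both $\Phi$ and $Y_{t-r}$ are non-decreasing in $(Y_t,G_r)$, and $Y_{t-r}$ depends on nothing else. Harris' inequality and \eqref{conc} give
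\[
Q_z\big(Y_{t-r}<(\la-\delta)V^e(r)\big)\le P_z^-\big(Y_{t-r}<(\la-\delta)V^e(r)\big)\le Ce^{-cV^e(r)}.
\]
Since $\la<\la_e$ and $\delta>0$ are arbitrary, the proof is complete.
\end{proof}

\section{Convergence of the extremal process}\label{sec.ep}

\begin{proof}[Proof of Theorem \ref{family}, assertion (ii)]
Let $h\in\HH$, and suppose first that $\kappa(h)=1$. We have $h\le H(\cdot-R)$ and $-\log u(r,y-R)\le C+y_+^2/V^e(r)$. Lemma \ref{grad}, with $(r,0)$ in place of $(\tau,r)$, therefore gives
\[
\frac{u_h(r,y)}{u(r,y)}\le\frac{u(r,y-R)}{u(r,y)}\le Ce^{Cy_+/V^e(r)},\qquad r\ge1,\ y\in\R.
\]
Take $x=m(t)+y$ in \eqref{stab}, and split the expectation according to whether $|Y_{t-r}/V^e(r)-\la_e|\le\delta$. On this event use Lemma \ref{ratio}. On its complement use the last display, the Cauchy--Schwarz inequality and Proposition \ref{loc}. Letting $t\uparrow\infty$, then $r\uparrow\infty$, then $\delta\downarrow0$, we obtain
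\[
\lim_{t\uparrow\infty}u_h(t,m(t)+y)=\lim_{t\uparrow\infty}u(t,m(t)+y)=w(y).
\]

For general $h\in\HH$, let $z=\la_e^{-1}\log\kappa(h)$, and apply this to $h(\cdot+z)$ with $y=-z$. With $\psi(x)=1-h(-x)$, the result is
\begin{equation}\label{laplace}
\lim_{t\uparrow\infty}\E\prod_k\psi\big(x_k(t)-m(t)\big)=\E\,e^{-We^{\la_bz}}=\E\,e^{-W\kappa(h)^\alpha}=\E\,e^{-W^{1/\alpha}S\kappa(h)}.
\end{equation}
By the exponential formula for Poisson processes, the right-hand side equals $\E\prod_{i,j}\psi(\pi_i+\s_e\Delta_j^{(i)})$. The process $\EE$ is a.s.\ finite on half-lines $[x,\infty)$, because only finitely many $\pi_i$ lie there and $D^\rho$ is locally finite and supported in $(-\infty,0]$. The maxima of $\EE_t$ are tight by (i). Taking for $\psi$ the product of $e^{-\phi}$, $\phi\in C_c^+(\R)$, with a continuous cut-off, we see that \eqref{laplace} implies the convergence of $\EE_t$ to $\EE$, jointly with the maximum.
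\end{proof}

\section{The case $A(x)\le x$}\label{sec.below}

\begin{proof}[Proof of Theorem \ref{below}]
Here $\la_b=\la_e=\sqrt2$ and $V(t)=t$. Choose $\delta,c_0\in(0,1/4)$ such that $A(q)\le(1-2c_0)q$ and $1-A(1-q)\ge(1+2c_0)q$ for $q\le\delta$. Since $A$ is upper semicontinuous, $\mathcal C$ is a compact subset of $[\delta,1-\delta]$. In particular $p_A>0$.

Let $\tilde m(t)=\sqrt2t-\frac1{2\sqrt2}\log t$ and $x=\tilde m(t)+y$ with $y\ge1$. Then $e^tP_x(Y_t<0)\to e^{-\sqrt2y}/\sqrt{4\pi}$. By \eqref{fk} and the Markov property,
\begin{equation}\label{split}
\frac{u(t,x)}{e^tP_x(Y_t<0)}=E_x^-\Big[e^{-I_1-I_2-I_3}\,F(r,Y_{t-r})\Big],\qquad F(r,y')=\frac{u(r,y')}{e^r\P(B_{V^e(r)}>y')}.
\end{equation}
Here $I_1,I_2,I_3$ are the integrals of $1-g(u(t-s,Y_s))$ over $[0,\delta t]$, $[\delta t,t-\delta t]$ and $[t-\delta t,t-r]$. We have $F\le1$. By \eqref{conc} and Lemma \ref{ratio}, $F(r,Y_{t-r})\to\gamma_\rho$ in probability as $t\uparrow\infty$ and then $r\uparrow\infty$. As in the upper bound of Proposition \ref{loc}, \eqref{first} and \eqref{conc} give $E_x^-I_3\le Ce^{-cr}$.

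By \eqref{bridge}, $Y_s=x-\sqrt2V(s)-R_s$, where
\[
R_s=\sqrt t\,\mathfrak z(A(s/t))+\frac{V(s)}t\Big(y-Y_t-\frac{\log t}{2\sqrt2}\Big)
\]
and $\mathfrak z$ is a standard Brownian bridge independent of $Y_t$. From the first moment bound and the inequality $Y^2/(2v)\ge\sqrt2Y-v$ we get
\begin{equation}\label{chern}
u(t-s,Y_s)\le\sqrt t\,\exp\big(-\sqrt2y-(s-V(s))+\sqrt2R_s\big).
\end{equation}
If $Y_s\ge t/2$, the prefactor in the Gaussian tail allows us to replace $\sqrt t$ by a constant.

For $s\le\delta t$, the event $R_s>c_0s+y/2$ has probability at most $Ce^{-c(s+y)}$. Off this event, $Y_s\ge t/2$ and $u(t-s,Y_s)\le Ce^{-c(s+y)}$. Hence $E_x^-I_1\le Ce^{-cy}$.

For $I_2$, we use the same $\mathfrak z$ for all $t$, and recall that $Y_t$ is tight. Almost surely $\max_{\mathcal C}\mathfrak z\ne0$, since this maximum is a strictly increasing function of $\mathfrak z(1/2)$ when the independent remainder of the bridge is fixed.

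Suppose that $\mathfrak z<0$ on $\mathcal C$. By compactness and upper semicontinuity, there is $\delta'>0$ such that each $q\in[\delta,1-\delta]$ satisfies $q-A(q)\ge\delta'$ or $\mathfrak z(A(q))\le-\delta'$. Then \eqref{chern} is at most $e^{-c\sqrt t}$ on the range of $I_2$. So $I_2\to0$ in probability.

Suppose instead that $\mathfrak z(q)>0$ for some $q\in\mathcal C$. For $s\in[qt,qt+t^{1/4}]$ we have $qt\le V(s)\le s$, and so $Y_s\le\sqrt2(t-s)-c\sqrt t$ with high probability. Since $V^e(r')\ge r'$ for all $r'$, Slepian's lemma bounds the maximal displacement over $(s,t]$ from below by $\bar M_{t-s}$ plus a Gaussian variable of variance $s-V(s)\le t^{1/4}$. Thus $u(t-s,Y_s)\to1$ uniformly in these $s$, and $I_2\to\infty$ in probability.

Inserting these estimates into \eqref{split}, we obtain
\[
\lim_{y\uparrow\infty}\limsup_{t\uparrow\infty}\Big|e^{\sqrt2y}u(t,\tilde m(t)+y)-\frac{\gamma_\rho p_A}{\sqrt{4\pi}}\Big|=0.
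\]
If $m(t)-\tilde m(t)\to z\in[-\infty,\infty]$ along a subsequence, then $u(t,\tilde m(t)+y)\to w(y-z)$ by Theorem \ref{main}. Since $\E W=1$, we have $w(y)\sim e^{-\sqrt2y}$ as $y\uparrow\infty$. Hence $z$ is finite and $e^{\sqrt2z}=\gamma_\rho p_A/\sqrt{4\pi}$.
\end{proof}

\section{The case of decreasing variance}\label{sec.concave}

In this section we prove Theorem \ref{concave}. Put $\vs(\theta)=\s(1-\theta)$, and extend it to a $C^2$ function on $[0,2]$ with $\vs'>0$. Let $\tilde\nu=\vs'/\vs$. The function $u$ solves
\[
\partial_\tau u=\tfrac12\vs(\tau/t)^2\,\partial_x^2u+f(u),\qquad u(0,\cdot)=H,
\]
and we let it evolve up to $\tau=2t$. Primes on functions of $\tau$ denote $\tau$-derivatives. Put
\[
\e(\tau)=\tilde\nu(\tau/t)/t,\qquad L(\tau)=(2\sqrt2\e)^{-1/3},\qquad L_0=L(0).
\]
Then $L\asymp t^{1/3}$ and $L'/L=O(1/t)$. For a number $b_0$ to be chosen, let
\begin{gather*}
b(\tau)=b_0+\int_0^\tau\vs(q/t)\big(\sqrt2-\omega_1\e(q)L(q)\big)dq,\\
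U(\tau,y)=u\big(\tau,b(\tau)+\vs(\tau/t)y\big),\qquad v=e^{\sqrt2y}U,\qquad N=e^{\sqrt2y}(U-f(U)).
\end{gather*}
The difference $b(t)-b_0$ is the sum of the first two terms in Theorem \ref{concave}. With $\eta=y/L$, a direct computation gives
\begin{equation}\label{veq}
\partial_\tau v=\frac12\partial_y^2v-\frac{\eta-\omega_1}{2L^2}\,v+\e L(\eta-\omega_1)\,\partial_yv-N.
\end{equation}
We define the front position $\xi(\tau)$ and the amplitude $a(\tau)$ by
\[
\int_\R\big(U(\tau,\xi+y)-w_*(y)\big)dy=0,\qquad a=e^{\sqrt2\xi}.
\]

\begin{lemma}\label{front}
The following hold uniformly in large $t$ and in $0<\tau\le2t$.
\begin{itemize}
\item[(a)] $0\le v\le Ca\,(1+(y-\xi)_+)e^{-(\xi-y)_+}$ and $0\le N\le Ca\,e^{-|y-\xi|}$.
\item[(b)] $\xi'\le CL^{-2}-\e\xi$.
\item[(c)] As $\tau\uparrow\infty$, we have $U(\tau,\xi+\cdot)\to w_*$, and
\[
\int N\,dy=a\big(\tfrac12+o(1)\big),\qquad\int(y-\xi)N\,dy=a\big(-\tfrac{y_0}2+o(1)\big).
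\]
\item[(d)] If $b_0=0$ and $\tau\le2L_0^2$, then $a\le C(1+\tau)^{-3/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that $U(\tau,\cdot)\succ w_*$, that is, $\vs\,w_*^{-1}(u(\tau,x))-x$ is non-decreasing in $x$. While $\vs$ is constant, this property is preserved by Lemma \ref{tp}(a), because $w_*(\cdot/\vs)$ is then a travelling wave. It is also preserved when $\vs$ jumps upwards. The claim follows by approximating $\vs$ by increasing step functions.

Consequently, if $\Omega$ has tail function $w_*$, then $U(\tau,\cdot)$ is the tail function of $T(\Omega)$ for a non-decreasing $1$-Lipschitz map $T$. Moreover $\E T(\Omega)=\xi+\mu$ with $\mu=\E\Omega$. Hence
\begin{equation}\label{disp}
T(\Omega)-\xi\le\Omega_++C,\qquad|T(\Omega)-\xi|\le|\Omega|+C.
\end{equation}
The first inequality, \eqref{y0} and the bound $0\le U-f(U)\le KU^2/2$ give (a).

For (b), note that $\int(u-H)\,dx=b+\vs(\xi+\mu)$. The derivative of the left-hand side is $\vs\int f(U)\,dy$. Since $w_*^{-1}\circ U$ has slope at least $1$, we have $\int f(U)\,dy\le\int f(w_*)\,dy=\sqrt2$. Thus $\xi'\le\omega_1\e L-\e(\xi+\mu)$.

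For (c), note that $u(\tau,\cdot)$ is the tail of the maximum of a BBM with horizon $\tau$ and decreasing variance. Divided by $\vs(\tau/t)$, this process satisfies (B) with $\s_b=\bar\s_b=1$, along any sequence of pairs $(t,\tau)$ with $\tau\to\infty$. Theorem \ref{family} and the uniform integrability in \eqref{disp} give $U(\tau,\xi+\cdot)\to w_*$. By (a), the two integrals divided by $a$ converge to the corresponding integrals for $w_*$. The function $v_*=e^{\sqrt2y}w_*$ satisfies $\frac12v_*''=e^{\sqrt2y}(w_*-f(w_*))$. By \eqref{y0}, $\int\frac12v_*''\,dy=\frac12$ and $\int\frac12yv_*''\,dy=-\frac{y_0}2$.

For (d), a concave speed function lies above its chord. By Slepian's lemma, the maximum is stochastically smaller than $\hat\vs\bar M_\tau$, where $\hat\vs^2$ is the average of $\vs^2$ over $[0,\tau/t]$. Here $\hat\vs\tau=\int_0^\tau\vs(q/t)dq+O(\tau^3/t^2)$ and $\hat\vs=\vs(\tau/t)+O(t^{-1/3})$, so that $\sqrt2\hat\vs\tau=b(\tau)+O(1)$. By \eqref{disp}, $\xi$ is within $O(1)$ of the median of $U$. Now \eqref{LS} gives $\xi\le-\frac3{2\sqrt2}\log(1+\tau)+C$.
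\end{proof}

We test \eqref{veq} against Airy functions. Let
\[
\chi_k(\eta)=\frac{\Ai(\eta-\omega_k)}{\Ai'(-\omega_k)},\qquad\chi=\chi_1,\qquad d_k=\frac{\omega_k-\omega_1}2,\qquad\mathcal L\phi=\frac12\phi''-\frac12(\eta-\omega_1)\phi.
\]
The $\chi_k$ are bounded on $\R$ and satisfy $\chi_k(0)=0$, $\chi_k'(0)=1$ and $\mathcal L\chi_k=-d_k\chi_k$. They form an orthonormal basis of $L^2(0,\infty)$, whose scalar product we denote by $\langle\cdot,\cdot\rangle$, and $\omega_k\asymp k^{2/3}$. We also have $\mathcal L\chi'=\frac12\chi$. Integration by parts then gives
\begin{equation}\label{inner}
\langle\chi,\chi'\rangle=0,\qquad\langle\chi_k,\chi'\rangle=\frac1{2d_k}\quad(k\ge2).
\end{equation}

Let $\mathcal T$ consist of the combinations of $\chi_k$ and $\chi_k'$ with polynomial coefficients. For $\phi\in\mathcal T$ put
\[
J_\phi(\tau)=L^{-2}\int_\R v(\tau,y)\phi(y/L)\,dy,\qquad J_k=J_{\chi_k}.
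\]
Below, constants may depend on $\phi$ and $k$. By Lemma \ref{front}(a), $|J_\phi|\le C\tilde a$, where $\tilde a=a(1+|\xi|)^C$. The half-line $y<0$ contributes only $O(\tilde aL^{-2})$. From \eqref{veq} we get the exact identity
\begin{equation}\label{Jeq}
J_\phi'=L^{-2}J_{\mathcal L\phi}-\e J_{((\eta-\omega_1)\phi)'}-\frac{L'}LJ_{2\phi+\eta\phi'}-L^{-2}\int N\phi(y/L)\,dy.
\end{equation}
Since $|\chi_k(\eta)|\le C|\eta|$, it follows that
\begin{equation}\label{Jk}
J_k'=-d_kL^{-2}J_k+O(\tilde a/t).
\end{equation}

\begin{lemma}\label{layer}
Let $b_0=-\s(1)\log t/\sqrt2$ and $j_0=2\sqrt\pi\,C_*\nu(1)$. Then $a\le C$ on $[L_0^2,2L_0^2]$, and $J_k(L_0^2)\to j_0e^{-d_k}$ for every $k$.
\end{lemma}

\begin{proof}
We first work with $b_0=0$. By Lemma \ref{front}(d), $\tilde a\le C(1+\tau)^{-5/4}$ for $\tau\le2L_0^2$. Integrating \eqref{Jk} from a fixed time $r$, we get
\[
tJ_k(L_0^2)=(e^{-d_k}+o(1))\,tJ_k(r)+O(r^{-1/4}).
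\]
As $t\uparrow\infty$, we have $t/L(r)^3\to2\sqrt2\nu(1)$ and $L\chi_k(y/L)\to y$. By dominated convergence,
\[
tJ_k(r)\to2\sqrt2\,\nu(1)\int_\R\bar u(r,y+\sqrt2r)\,ye^{\sqrt2y}dy.
\]
The half-line $y<0$ contributes $O(r^{-5/4})$. By (F1), the right-hand side tends to $j_0$ as $r\uparrow\infty$. Thus $tJ_k(L_0^2)\to j_0e^{-d_k}$.

Passing to the stated value of $b_0$ replaces $v(\tau,y)$ by $e^{\sqrt2y_*}v(\tau,y-y_*)$, where $y_*=\vs(0)\log t/(\sqrt2\,\vs(\tau/t))$. For $\tau\le2L_0^2$ we have $e^{\sqrt2y_*}=t(1+o(1))$. The bound on $a$ follows, because $L_0^3\asymp t$. The translation by $y_*$ changes $tJ_k(L_0^2)$ by $O((\log t)^C/L)$, by Lemma \ref{front}(a) and (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{concave}]
Take $b_0$ as in Lemma \ref{layer}. Let $j$ be the solution on $[0,1]$ of
\begin{equation}\label{ode}
\frac{dj}{d\theta}=\Big(\frac{\tilde\nu'}{2\tilde\nu}-\frac{\tilde\nu}2\Big)j-\tilde\nu\,\big(j\log j-\sqrt2y_0\,j\big),\qquad j(0)=j_0.
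\end{equation}
This is equivalent to
\[
(\vs\log j)'=\frac{\vs\tilde\nu'}{2\tilde\nu}+\Big(\sqrt2y_0-\frac12\Big)\vs'.
\]
So $j$ is unique and positive, and $\s(0)\log j(1)=c_\s$. By Lemma \ref{front}(c), $m(t)=b(t)+\s(0)\xi(t)+o(1)$. It therefore suffices to prove that $a(t)\to j(1)$.

Let $\Theta(q)=j_0\sum_{k\ge2}e^{-d_kq}$. Fix $a_*$ larger than $\max j+\Theta(2)+1$ and larger than the bound in Lemma \ref{layer}. Let $\tau_*$ be the first time after $L_0^2$ at which $a=a_*$, or $\tau_*=t$ if this does not happen before $t$. Then $\tau_*\ge2L_0^2$. By Lemma \ref{front}(b), on the interval $I=[L_0^2,\tau_*+L_0^2]$ we have
\begin{equation}\label{apriori}
\tilde a\le C,\qquad a'\le CL_0^{-2}.
\end{equation}
All error terms below are uniform on $I$.

\emph{Step 1: the profile.} By \eqref{Jk} and Lemma \ref{layer}, $J_1'=O(1/t)$ and $J_k=j_0e^{-d_k\tau/L_0^2}+o(1)$ for each $k\ge2$. We claim that, for every $\phi\in\mathcal T$,
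\begin{equation}\label{profile}
J_\phi=J_1\langle\chi,\phi\rangle+j_0\sum_{k\ge2}e^{-d_k\tau/L_0^2}\langle\chi_k,\phi\rangle+o(1).
\end{equation}
This holds when $\phi$ is a finite linear combination of the $\chi_k$. We have $J_\phi=\int_0^\infty L^{-1}v(\tau,L\eta)\phi(\eta)\,d\eta+o(1)$ and $L^{-1}v(\tau,L\eta)\le C(1+\eta)$. So it is enough to know that these combinations are dense in $L^2((0,\infty),(1+\eta)^4d\eta)$. They are, because the coefficients of a function in $C_c^\infty(0,\infty)$ decay faster than any power of $k$, while the weighted norms of the $\chi_k$ grow polynomially.

\emph{Step 2: the amplitude.} Take $\phi=\chi'$ in \eqref{Jeq}. By Lemma \ref{front}(a) and (c),
\[
L^2J_{\chi'}'=\tfrac12(J_1-a)+o(1).
\]
Integrate this over a subinterval of $I$ of length $\delta L_0^2$, and evaluate $J_{\chi'}$ at its endpoints by \eqref{profile} and \eqref{inner}. The result is that the average of $a-J_1-\Theta(\tau/L_0^2)$ over the subinterval is $o(1)$, for each fixed $\delta\in(0,1)$. Here we used that $L\sim L_0$ for $\tau=O(L_0^2)$, and that the sum in \eqref{profile} tends to zero as $\tau/L_0^2\to\infty$.

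By \eqref{apriori}, $a(\tau)$ is at most $C\delta$ above its average over $[\tau-\delta L_0^2,\tau]$, and at most $C\delta$ below its average over $[\tau,\tau+\delta L_0^2]$. Letting $\delta\downarrow0$, we get
\begin{equation}\label{match}
a(\tau)=J_1(\tau)+\Theta(\tau/L_0^2)+o(1),\qquad2L_0^2\le\tau\le\tau_*.
\end{equation}

\emph{Step 3: the slow evolution.} Take $\phi=\chi$ in \eqref{Jeq}. We have $\mathcal L\chi=0$, $\langle\chi,((\eta-\omega_1)\chi)'\rangle=\frac12$ and $\langle\chi,2\chi+\eta\chi'\rangle=\frac32$. By Lemma \ref{front}(a) and (c),
\[
L^{-2}\int N\chi(y/L)\,dy=L^{-3}\Big(\frac{a(\xi-y_0)}2+o(1)\Big)=\e\big(a\log a-\sqrt2y_0a+o(1)\big).
\]
Since $t\e=\tilde\nu$ and $3tL'/L=-\tilde\nu'/\tilde\nu$, equation \eqref{profile} gives
\[
tJ_1'=\Big(\frac{\tilde\nu'}{2\tilde\nu}-\frac{\tilde\nu}2\Big)J_1-\tilde\nu\big(a\log a-\sqrt2y_0a\big)+O\big(e^{-d_2\tau/L_0^2}\big)+o(1).
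\]
The functions $\theta\mapsto J_1(\theta t)$ are uniformly Lipschitz, and $J_1(L_0^2)\to j_0$. By \eqref{match}, every subsequential limit solves \eqref{ode}. Hence $J_1(\tau)-j(\tau/t)\to0$ uniformly on $[L_0^2,\tau_*]$.

Now \eqref{match} and the choice of $a_*$ show that $a(\tau_*)<a_*$ for large $t$. So $\tau_*=t$, and $a(t)\to j(1)$.
\end{proof}

\begin{remark}
The term $j\log j$ in \eqref{ode} is the branching mechanism of Neveu's continuous-state branching process, which is known to govern BBM with absorption on the same scale \cite{BBS}. Its transition laws are stable, in agreement with the factor $S$ in Theorem \ref{main}.
\end{remark}

\end{document}
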